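# Rough dampings in negative curvature: the sharp regularity threshold for exponential decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact negatively curved surface, every nonzero smooth damping makes the energy of smooth waves decay exponentially, even without geometric control. We determine how much of this survives for rough dampings. Exponential decay holds for all nonzero Hölder dampings, and for discontinuous ones such as the characteristic function of a small disc. For every modulus of continuity that is not Hölder, it fails for some damping with that modulus. For the modulus $\exp(-|\log r|^\theta)$, the optimal rate is $\exp(-ct^{1/(2-\theta)})$. The counterexamples exist in every dimension. They show that, in negative curvature, geometric control is necessary and sufficient for exponential decay to persist under small continuous perturbations of the damping.

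**Contents.** 1. Notation and main results. 2. Long-time estimates for smooth complex symbols. 3. Proof of Theorem 2. 4. Proof of Theorem 3.

## 1. Notation and main results

Let $M$ be a smooth compact connected Riemannian manifold without boundary, and let $0\le a\in L^\infty(M)$. We study the equation
$$(\partial_t^2-\Delta+a(x)\partial_t)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).\tag{1.1}$$
Its energy $E(u)(t)=\frac12\int_M(|\nabla u|^2+|\partial_tu|^2)$ is nonincreasing. Set
$$R_a(t)=\sup\big\{E(u)(t)^{1/2}:\ \|(u_0,u_1)\|_{H^2\times H^1}\le1\big\}.$$
We say that $a$ gives *exponential decay* if $R_a(t)\le Ce^{-ct}$ for some $C,c>0$. By interpolation, one may replace $H^2\times H^1$ by $H^{1+s}\times H^s$ for any $s>0$. By Baire's theorem, it is also equivalent to ask that each solution with $C^\infty$ data decay at some exponential rate.

The endpoint $s=0$ is uniform stabilization. For continuous $a$, it is equivalent to the geometric control condition (GCC), which asks that every geodesic meet $\{a>0\}$ [RT74, BLR92]. For discontinuous $a$, Burq and Gérard [BG20] found the right condition for polygons of $\mathbb T^2$ and conjectured a criterion for all bounded dampings. Rouveyrol [Rou23] gave a sufficient condition for polyhedra of $\mathbb T^d$, and Jaye and Sethi [JS26] treated dampings with some Sobolev regularity on $\mathbb T^2$.

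We do not settle the Burq–Gérard conjecture. We study the complementary question of whether rough dampings can give exponential decay when geometric control fails. On tori, polynomial decay is then the rule [AL14]. In negative curvature, the answer for smooth dampings is as follows. It builds on [BD18, DJ18] and, for surfaces, removes the pressure condition of [Sch11]. An *Anosov surface* is a surface whose geodesic flow is Anosov, for example one of negative curvature.

**Theorem 1** ([Jin20] in constant curvature, [DJN22] in general). *On an Anosov surface, every $a\in C^\infty(M)$ with $a\ge0$ and $a\not\equiv0$ gives exponential decay.*

Decay is not a monotone function of the damping, so one cannot treat a rough $a$ by comparison with a smooth minorant. We measure roughness in the mean along geodesics:
$$\Omega_a(r)=\sup_\gamma\int_0^1\operatorname{osc}_{B(\gamma(t),r)}a\;dt.$$
Here $\gamma$ runs over unit speed geodesics and osc is the essential oscillation.

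**Theorem 2.** *Let $M$ be an Anosov surface. Let $0\le a\in L^\infty(M)$ be bounded below by a positive constant a.e. on some nonempty open set. Assume that for some $\theta\in(0,1]$ and $C,c>0$,*
$$\Omega_a(r)\le C\exp(-c|\log r|^\theta),\qquad 0<r<1.\tag{1.2}$$
*Then $R_a(t)\le C'\exp(-c't^{1/(2-\theta)})$ for some $C',c'>0$. In particular, $a$ gives exponential decay when $\theta=1$.*

The case $\theta=1$ contains all nonzero Hölder dampings. It also contains the characteristic function of any nonempty open set bounded by finitely many smooth compact arcs of nonvanishing geodesic curvature. Indeed, near such an arc, the signed distance $f$ to it satisfies $|f'|+|f''|\ge c$ along geodesics, so $\Omega_a(r)\le Cr^{1/2}$.

A *modulus* is a positive, nondecreasing, concave function $\omega$ on $(0,\infty)$ with $\omega(0^+)=0$. It is *Hölder* if $\omega(r)=O(r^\alpha)$ as $r\to0$ for some $\alpha>0$.

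**Theorem 3.** *Let $M$ have negative sectional curvature and dimension $d\ge2$. Let $0\le b\in C^\infty(M)$, $b\not\equiv0$, vanish along a closed geodesic. Let $\omega$ be a modulus that is not Hölder, and let $0<\epsilon\le1/2$. Then there is a continuous damping $a$ such that:*

1. *$|a-b|\le\epsilon b$, and $a=b$ outside two balls of radius $\epsilon$;*
2. *$a-b$ has modulus of continuity $\epsilon\omega$;*
3. *$a$ does not give exponential decay.*

*If $\omega(r)=\exp(-|\log r|^\theta)$ near $0$, with $0<\theta<1$, one can also arrange that $R_a(t_j)\ge\exp(-Ct_j^{1/(2-\theta)})$ along a sequence $t_j\to\infty$.*

The exponent in Theorem 2 is therefore optimal on every negatively curved surface. We also obtain two necessary and sufficient conditions.

**Corollary 1.1.** *Let $M$ be a negatively curved surface and $\omega$ a modulus. All nonzero dampings with modulus of continuity $O(\omega)$ give exponential decay if and only if $\omega$ is Hölder.*

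**Corollary 1.2.** *Let $M$ be negatively curved, of any dimension $d\geq 2$, and let $b\ge0$ be continuous. All continuous dampings in some uniform neighborhood of $b$ give exponential decay if and only if $b$ satisfies (GCC).*

The fractal uncertainty principle enters only through the key estimate of [DJN22], which concerns fixed smooth symbols. We make that estimate uniform over complex perturbations, by an argument modeled on Hartogs' lemma. We then pass to rough dampings by complex interpolation, in the manner of Stein, acting on the Littlewood–Paley pieces of the damping.

For Theorem 3 we add oscillations of wavelength about $1/\lambda$ and amplitude $\mu\approx\omega(1/\lambda)$ to $b$ in two small balls. These act as Bragg mirrors. They face each other along a geodesic that stays undamped for a time comparable to $\log\lambda$, and the resulting cavity decays at a rate of order $\log(1/\mu)/\log\lambda$.

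The coupled equations describing the mirrors are classical in optics [KS72]. Lacunary oscillating coefficients were used to trap waves in [CZ02], and a similar balance between reflection coefficient and travel time governs the resonances of [GW21]. Burq and Christianson [BC15] showed that exponential decay can fail for a smooth damping with one undamped hyperbolic geodesic, on a surface that is not Anosov.

Section 2 contains the uniform estimate for smooth symbols. Section 3 proves Theorem 2. Section 4 proves Theorem 3 and the corollaries, and ends with some remarks.

## 2. Long-time estimates for smooth complex symbols

In Sections 2 and 3, $M$ is an Anosov surface. Unmarked norms are $L^2$ norms or $L^2$ operator norms. Set
$$Q=\sqrt{-\Delta},\qquad U(t)=e^{-itQ},\qquad \Lambda=\log(1/h),\quad 0<h\le1/2,$$
and let $\varphi_t$ be the Hamiltonian flow of $|\xi|$. Functions on $M$ or $S^*M$ are viewed as homogeneous functions of degree $0$ on $T^*M\setminus0$.

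Fix a linear semiclassical quantization with $\mathrm{WF}_h(\mathrm{Op}_h(p))\subset\operatorname{supp}p$. Fix $\chi_0,\chi\in C_c^\infty((1/2,2);[0,1])$ with $\chi_0=1$ near $1$ and $\chi=1$ near $\operatorname{supp}\chi_0$. We also write $\chi$ for the symbol $\chi(|\xi|)$, so that $\chi(hQ)=\mathrm{Op}_h(\chi)+O(h)$.

The remainders in the symbolic calculus, the sharp Gårding inequality and Egorov's theorem involve finitely many derivatives [Zwo12]. Hence there is $N_0$ such that, for smooth $p$ supported in $\{1/2\le|\xi|\le2\}$, $f\in C^\infty(M)$ and $0\le t\le1$,
$$\|\mathrm{Op}_h(p)\|\le\sup|p|+Ch^{1/2}\|p\|_{C^{N_0}},\tag{2.1}$$
$$\|U(-t)fU(t)\mathrm{Op}_h(p)-\mathrm{Op}_h((f\circ\varphi_t)p)\|\le Ch\|f\|_{C^{N_0}}\|p\|_{C^{N_0}},\tag{2.2}$$
$$\|[Q,f]\|+h^{-1}\|[\chi_0(hQ),f]\|\le C\|f\|_{C^{N_0}}.\tag{2.3}$$

**Proposition 2.1** ([DJN22], §3.1 and Proposition 3.2). *There are $\varepsilon_0,C_0>0$ and positive integers $T=T(h)\le C_0\Lambda$, depending only on $M$, with the following property. Let $\mathcal V_1,\mathcal V_\star\subset T^*M\setminus0$ be conic open sets whose complements have nonempty interiors, with $\operatorname{diam}(\mathcal V_1\cap S^*M)<\varepsilon_0$. Then there is $\beta>0$, depending only on these sets, such that the following holds.*

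*Let $a_w\in C_c^\infty(\mathcal V_w\cap\{1/4<|\xi|<4\})$, $w\in\{1,\star\}$, be independent of $h$, with $a_1,a_\star\ge0$ and $a_1+a_\star\le1$. Set $A_w=\mathrm{Op}_h(a_w)$. Then*
$$\|U(1)A_{w_{T-1}}\cdots U(1)A_{w_0}\|\le Ch^\beta\qquad\text{for all }(w_0,\dots,w_{T-1})\in\{1,\star\}^T,$$
*where $C$ depends on $A_1$ and $A_\star$.*

The propagator used in [DJN22] agrees with $U(t)$ on the spectral window $hQ\in[1/4,4]$, so the two formulations differ by $O(h^\infty)$.

For $q\in C^\infty(S^*M;\mathbb C)$ put
$$F_h(q)=\big(U(1)\mathrm{Op}_h(\chi e^{-q})\big)^T,\qquad G_h(q)=\Lambda^{-1}\log\|F_h(q)\|.$$
The map $F_h$ is continuous and holomorphic in $q$. Thus $G_h$ is upper semicontinuous, and subharmonic on complex lines. By (2.1), on each bounded subset of $C^{N_0}$, $G_h$ is bounded above uniformly in $h$, and
$$\limsup_{h\to0}G_h(q)\le C_0\max\big(0,\sup(-\operatorname{Re}q)\big).\tag{2.4}$$

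**Proposition 2.2.** *Let $q_*\in C^\infty(S^*M)$ be nonnegative and not identically zero. There are $N_1\in\mathbb N$ and $\beta_0,\varepsilon_1,h_1>0$ such that $\|F_h(q)\|\le h^{\beta_0}$ for all $h\le h_1$ and all smooth complex $q$ with $\|q-q_*\|_{C^{N_1}}\le\varepsilon_1$.*

*Proof.* **Step 1: a fixed real symbol.** Choose $\mathcal V_1$ of small diameter, with $q_*\ge c_0>0$ on it. Choose a smooth nonnegative partition $1=p_1+p_\star$ on $S^*M$, with $\operatorname{supp}p_1\subset\mathcal V_1$ and $p_1=1$ on a nonempty open set. Let $\mathcal V_\star$ be a conic neighborhood of $\operatorname{supp}p_\star$ whose complement has nonempty interior.

Let $q$ be real with $\|q-q_*\|_\infty\le\eta$. Apply Proposition 2.1 to $a_w=\chi e^{-q-\eta}p_w$, and set
$$\Phi(z)=\big(U(1)(zA_1+A_\star)\big)^T,\qquad\text{so that}\quad F_h(q)=e^{\eta T}\Phi(1).$$
For $|z|=e^{c_0}$ we have $|za_1+a_\star|\le e^{-q_*}(e^{c_0}p_1+p_\star)\le1$. So $\|\Phi(z)\|\le2$ for small $h$, by (2.1). For $|z|=r_0$, expanding the product gives
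$$\|\Phi(z)\|\le Ch^\beta(1+r_0)^T\le Ch^{\beta/2}$$
if $r_0<1$ is small in terms of $\beta$ and $C_0$.

The three circles theorem yields $\|\Phi(1)\|\le Ch^{2\beta_1}$, where $\beta_1>0$ is independent of $q$ and $\eta$. Taking $\eta=\eta_1:=\beta_1/C_0$, we get $\limsup G_h(q)\le-\beta_1$.

**Step 2: a fixed complex symbol.** Let $q=q'+iq''$ with $q',q''$ real and $\|q-q_*\|_\infty\le\eta_0\le\eta_1/3$. Consider the subharmonic function $z\mapsto G_h(q'+zq'')$ on the half-disc $\{|z|\le2,\ \operatorname{Im}z\ge0\}$. Its upper limit as $h\to0$ is at most $-\beta_1$ on the diameter, by Step 1. It is at most $3C_0\eta_0$ on the arc, by (2.4).

Let $m_0>0$ be the harmonic measure of the diameter seen from $z=i$. Fatou's lemma gives $\limsup G_h(q)\le-m_0\beta_1+3C_0\eta_0$. Fixing $\eta_0$ small, we obtain $\beta_0>0$ such that
$$\limsup_{h\to0}G_h(q)\le-2\beta_0\qquad\text{for every smooth }q\text{ with }\|q-q_*\|_\infty\le\eta_0.\tag{2.5}$$

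**Step 3: uniformity.** Suppose the proposition fails for this $\beta_0$. Then there are $h_n\to0$ and smooth $d_n$, $n\geq1$, with
$$\|d_n\|_{C^n}\le\eta_04^{-n},\qquad G_{h_n}(q_*+d_n)>-\beta_0.$$
For a sequence $z=(z_j)$ in the closed unit disc, set $q(z)=q_*+\sum_{j\ge1}2^jz_jd_j$. The series converges in $C^\infty$ uniformly in $z$, and $\|q(z)-q_*\|_\infty\le\eta_0$. In particular $G_{h_n}(q(z))\le C_1$ for all $n$ and $z$.

The symbol $q_*+d_n$ corresponds to $z_n=2^{-n}$ and $z_j=0$ for $j\ne n$. Apply the Poisson inequality in the first $J$ variables and let $J\to\infty$, using upper semicontinuity and Fatou's lemma. With $dz$ the Haar probability measure on $\{|z_j|=1\text{ for all }j\}$, this gives
$$G_{h_n}(q_*+d_n)-C_1\le\frac{1-2^{-n}}{1+2^{-n}}\int\big(G_{h_n}(q(z))-C_1\big)\,dz.$$
Here we used that the integrand is nonpositive and bounded the Poisson kernel from below. Fatou's lemma and (2.5) now give $\limsup G_{h_n}(q_*+d_n)\le-2\beta_0$, a contradiction. $\square$

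## 3. Proof of Theorem 2

### 3.1. Regularization and interpolation

For large integers $k$, let $a_k(x)$ be the average of $a(\exp_x(e^{-k}v))$ against a fixed smooth radial probability density supported in $\{|v|<1\}$. Put
$$q_k=\frac12\int_0^1a_k\circ\varphi_t\,dt.$$
There is a nonzero smooth $\underline a\ge0$ with $a_k\ge\underline a$ for all large $k$. Set $q_*=\frac12\int_0^1\underline a\circ\varphi_t\,dt$.

Since $|a_k-a_{k-1}|(x)\le\operatorname{osc}_{B(x,e^{1-k})}a$, assumption (1.2) gives, for some $c_1>0$,
$$q_k\ge q_*,\qquad\|q_k-q_{k-1}\|_\infty\le Ce^{-c_1k^\theta},\qquad\|a_k\|_{C^j}+\|q_k\|_{C^j}\le C_je^{jk}.\tag{3.1}$$

We set $K=\lfloor\varepsilon\Lambda\rfloor$, where $\varepsilon\in(0,1)$ is chosen after the other parameters below. Finitely many fixed powers of $e^K$ occur in the proof, and we take $\varepsilon$ so small that each is at most $h^{-1/4}$.

**Proposition 3.1.** *There is $c>0$ such that $\|F_h(q_K)\|\le2e^{-c\Lambda^\theta}$ for small $h$.*

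*Proof.* Take $N_1,\beta_0,\varepsilon_1$ from Proposition 2.2 and set $N=2N_1+2$. We will choose a large integer $K_0$, then a small $\delta\in(0,1/2]$ with $N\delta\le c_1/2$. Put
$$\zeta_0=\delta\Lambda^{\theta-1},\qquad\phi(\zeta)=\frac{2\zeta_0}{\zeta+\zeta_0}.$$
On the strip $0\le\operatorname{Re}\zeta\le1$, define
$$q(\zeta)=q_*+\phi(\zeta)\Big(q_{K_0}-q_*+\sum_{k=K_0+1}^Ke^{-Nk(\zeta-\zeta_0)}(q_k-q_{k-1})\Big).$$
This family is holomorphic, and $q(\zeta_0)=q_K$.

*Bound on the whole strip.* We can rewrite
$$q(\zeta)=q_*+\phi(\zeta)(q_K-q_*)+\sum_{k=K_0+1}^K\phi(\zeta)\big(e^{-Nk(\zeta-\zeta_0)}-1\big)(q_k-q_{k-1}).$$
The first two terms have nonnegative real part, since $\operatorname{Re}\phi\ge0$ and $q_K\ge q_*$. As $|\zeta-\zeta_0|\le|\zeta+\zeta_0|$,
$$\big|\phi(\zeta)(e^{-Nk(\zeta-\zeta_0)}-1)\big|\le2\zeta_0Nk\,e^{Nk\zeta_0}.$$
For $k\le\Lambda$ we have $Nk\zeta_0\le N\delta k^\theta\le c_1k^\theta/2$. So (3.1) gives
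$$\operatorname{Re}q(\zeta)\ge-CN\zeta_0\sum_{k>K_0}ke^{-c_1k^\theta/2}\ge-\frac{\beta_0}{2C_0}\zeta_0,$$
where the last inequality fixes $K_0$, independently of $\delta$.

Moreover, $\|\chi e^{-q(\zeta)}\|_{C^{N_0}}$ is bounded by a constant times a fixed power of $e^K$. By (2.1) and $T\le C_0\Lambda$,
$$\|F_h(q(\zeta))\|\le\big(e^{\beta_0\zeta_0/(2C_0)}+Ch^{1/4}\big)^T\le2e^{\beta_0\zeta_0\Lambda/2}.$$

*Bound on the line $\operatorname{Re}\zeta=1$.* There $|\phi|\le2\delta$ and $\operatorname{Re}(\zeta-\zeta_0)\ge1/2$. Hence
$$\|q(\zeta)-q_*\|_{C^{N_1}}\le C\delta\Big(e^{N_1K_0}+\sum_ke^{-Nk/2+N_1k}\Big)\le\varepsilon_1$$
if $\delta$ is small enough. Proposition 2.2 gives $\|F_h(q(\zeta))\|\le e^{-\beta_0\Lambda}$ on this line.

The three lines theorem at $\zeta=\zeta_0$ yields
$$\|F_h(q_K)\|\le2e^{\beta_0\zeta_0\Lambda/2}e^{-\beta_0\zeta_0\Lambda}=2e^{-\beta_0\delta\Lambda^\theta/2}.\qquad\square$$

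### 3.2. The damped propagator

Let $V(t)=\exp(-t(iQ+a_K/2))$, a contraction semigroup. The operator $W(t)=U(-t)V(t)$ solves the dissipative equation
$$W'=-\tfrac12U(-t)a_KU(t)W.$$
By (2.2), the operator $\mathrm{Op}_h\big(\chi\exp(-\frac12\int_0^ta_K\circ\varphi_s\,ds)\big)$ solves it up to $O(h^{1/4})$ for $0\le t\le1$. Duhamel's formula gives
$$V(1)\chi(hQ)=U(1)\mathrm{Op}_h(\chi e^{-q_K})+O(h^{1/4}).$$

By (2.3) and Duhamel's formula, $[V(j),\chi_0(hQ)]=O(jh^{1/4})$. Hence $(1-\chi(hQ))V(j)\chi_0(hQ)=O(jh^{1/4})$. Inserting $\chi(hQ)$ at each integer time, we find
$$V(T)\chi_0(hQ)=F_h(q_K)\chi_0(hQ)+O(T^2h^{1/4}).$$
Proposition 3.1 therefore gives
$$\|V(T)\chi_0(hQ)\|\le Ce^{-c\Lambda^\theta}.\tag{3.2}$$

### 3.3. Resolvent estimate and conclusion

Let $P(z)=-\Delta+z^2+za$.

**Proposition 3.2.** *There are $c_2,\lambda_0>0$ such that $\|P(z)^{-1}\|\le1$ whenever $z=-\sigma\pm i\lambda$, $\lambda\ge\lambda_0$ and $-1\le\sigma\le c_2(\log\lambda)^{\theta-1}$.*

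*Proof.* By complex conjugation we may take $z=-\sigma-i\lambda$. Set $h=1/\lambda$ and $D=Q-\lambda$. Since $P(z):H^2\to L^2$ is Fredholm of index zero, it suffices to rule out $u\in H^2$ with $\|u\|=1$ and $\|P(z)u\|\le1$. For such a $u$,
$$Du=i\lambda(Q+\lambda)^{-1}(a-2\sigma)u+O(h).\tag{3.3}$$
In particular $\|Du\|\le C$, so $v=\chi_0(hQ)u$ satisfies $\|u-v\|\le Ch$.

We first show that $a$ can be replaced by $a_K$. Put $r=e^{-K}$, and let $\Theta$ be the regularization at scale $r$ of the function $y\mapsto\operatorname{osc}_{B(y,2r)}a$. Then $\|\Theta\|_{C^j}\le C_jr^{-j}$, and
$$|a-a_K|(x)\le\Theta(x)\le\operatorname{osc}_{B(x,3r)}a,$$
the first inequality holding almost everywhere. If $w=\chi(hQ)w$, then (2.1) and (2.2) give
$$\int_0^1\|\Theta^{1/2}U(t)w\|^2dt\le\big(\Omega_a(3r)+Ch^{1/4}\big)\|w\|^2.$$
Apply this to $w=v$ and $w=Dv$ in the identity
$$v=\int_0^1e^{-itD}\big(v+i(1-t)Dv\big)\,dt.$$
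Together with (1.2) and $K=\lfloor\varepsilon\Lambda\rfloor$, this yields
$$\|(a-a_K)u\|\le C\|\Theta^{1/2}v\|+Ch\le Ce^{-c\Lambda^\theta}.$$

Next, we have $\lambda(Q+\lambda)^{-1}=\frac12-\frac12(Q+\lambda)^{-1}D$. By (2.3), $\|D(a_K-2\sigma)u\|\le Ch^{-1/4}$. Thus (3.3) becomes
$$Du=\tfrac i2(a_K-2\sigma)u+O(e^{-c\Lambda^\theta}),$$
that is, $\|(iQ+a_K/2+z)u\|\le Ce^{-c\Lambda^\theta}$. Finally,
$$u=e^{-zT}V(T)u+\int_0^Te^{-zt}V(t)(iQ+a_K/2+z)u\,dt.$$
With (3.2), this implies
$$1\le CT\,e^{C_0c_2\Lambda^\theta}e^{-c\Lambda^\theta}.$$
This is impossible if $c_2$ is small and $\lambda$ is large. $\square$

Let $\mathcal A(u,v)=(v,\Delta u-av)$ on the energy space $(H^1/\mathbb C)\times L^2$. It generates a contraction semigroup, has compact resolvent, and has domain $(H^2/\mathbb C)\times H^1$.

It has no imaginary eigenvalue. Indeed, $0$ is excluded because $\int a>0$. If $P(i\lambda)u=0$ with $\lambda\ne0$ real, then $au=0$. So $u$ is an eigenfunction of $\Delta$ vanishing on an open set, and $u=0$.

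The solution of $(z-\mathcal A)(u,v)=(f_0,f_1)$ is
$$u=P(z)^{-1}(f_1+(z+a)f_0),\qquad v=zu-f_0.$$
After decreasing $c_2$ to handle bounded frequencies, Proposition 3.2 gives $\|(z-\mathcal A)^{-1}\|\le C(1+|z|)^2$ in the region
$$-c_2\big(\log(e+|\operatorname{Im}z|)\big)^{\theta-1}\le\operatorname{Re}z\le\tfrac12.$$
In the formula
$$e^{t\mathcal A}(1-\mathcal A)^{-5}=\frac1{2\pi i}\int_{\operatorname{Re}z=1/2}e^{tz}(1-z)^{-5}(z-\mathcal A)^{-1}dz,$$
move the contour to the left boundary of this region. We obtain
$$\|e^{t\mathcal A}(1-\mathcal A)^{-5}\|\le C\sup_{y\ge1}e^{-c_2ty^{\theta-1}-y}\le Ce^{-ct^{1/(2-\theta)}}.$$
The moment inequality $\|(1-\mathcal A)^{-1}X\|\le C\|X\|^{4/5}\|(1-\mathcal A)^{-5}X\|^{1/5}$ gives the same bound for $e^{t\mathcal A}(1-\mathcal A)^{-1}$, with other constants. This proves Theorem 2. $\square$

## 4. Proof of Theorem 3

From now on $M$, $b$, $\omega$ and $\epsilon$ are as in Theorem 3. We use standard properties of geodesic flows in negative curvature, for which we refer to [KH95].

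### 4.1. Geodesics with a long undamped stretch

**Lemma 4.1.** *There exist points $p_\pm$, constants $\rho,b_*,C,\ell>0$, numbers $\tau_n=\tau_0+n\ell/2$ and unit speed geodesics $\gamma_n:\mathbb R\to M$ with the following properties. The number $10\rho$ is smaller than $1$, $\epsilon$ and the injectivity radius. The closed balls $\overline B(p_\pm,4\rho)$ are disjoint and contained in $\{b>0\}$. For large $n$:*

1. *$\gamma_n(\pm\tau_n)\to p_\pm$, and $\gamma_n(s)\in B(p_\pm,3\rho)$ implies $|s\mp\tau_n|\le4\rho$;*
2. *$\int_{-\tau_n}^{\tau_n}b(\gamma_n(s))\,ds\le C$;*
3. *$\int_{\tau_n}^{\tau_n+t}b(\gamma_n(\pm s))\,ds\ge b_*t-C$ for all $t\ge0$.*

*Proof.* Let $\gamma$ be a closed geodesic, of length $\ell$, on which $b$ vanishes. Closed orbits are dense, so some closed geodesic $\gamma'$ meets $\{b>0\}$.

By joining endpoints at infinity of lifts of $\gamma$ and $\gamma'$, we obtain two geodesics $\gamma_\pm$. The geodesic $\gamma_-$ is asymptotic to $\gamma'$ in the past and to $\gamma$ in the future. The geodesic $\gamma_+$ is asymptotic to $\gamma$ in the past and to $\gamma'$ in the future. All these convergences are exponential in $S^*M$.

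The geodesics $\gamma_\pm$ are not closed. They are distinct even up to orientation, because $\gamma$ and its reverse are different orbits in $S^*M$. Their crossings with themselves, with each other and with $\gamma\cup\gamma'$ are therefore transversal, and occur at countably many times.

Both $\gamma_\pm$ meet $\{b>0\}$. We can thus choose their origins so that $p_\pm=\gamma_\pm(0)$ lies in $\{b>0\}$ and is not a crossing. Their ends accumulate only on $\gamma\cup\gamma'$. So for small $\rho$, the only passage of $\gamma_-$ or $\gamma_+$ through $B(p_\pm,4\rho)$ is $\gamma_\pm((-4\rho,4\rho))$.

For a suitable $\tau_0$, the vectors $\dot\gamma_-(\tau_n)$ and $\dot\gamma_+(-\tau_n)$ are within $Ce^{-cn}$ of each other. The local product structure provides a geodesic $\gamma_n$ with
$$\operatorname{dist}\big(\gamma_n(s),\gamma_\pm(s\mp\tau_n)\big)\le Ce^{-cn}\qquad\text{for }\pm s\ge0.$$
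This gives (1). It gives (2) because $b\le C\operatorname{dist}(\cdot,\gamma)$. It gives (3) because $b$ has positive mean on $\gamma'$. $\square$

### 4.2. A cavity between two mirrors

**Proposition 4.2.** *There are $\kappa,\nu,\mu_0,C>0$ with the following property. Let $a'\in C^\infty(M)$ satisfy $b/2\le a'\le2b$. Let $n$ be large enough, depending on $a'$, and put $\tau=\tau_n$ and $\lambda=e^{\tau/\kappa}$. Let $\lambda^{-\nu}\le\mu\le\mu_0$. Then there exist:*

- *a real $\Gamma\in C_c^\infty(B(p_-,2\rho)\cup B(p_+,2\rho))$ with $|\Gamma|\le4\mu$ and $|\nabla\Gamma|\le C\mu\lambda$;*
- *a number $z=-\sigma+i\lambda$ with $0<\sigma\le\tau^{-1}\log(1/\mu)$;*
- *a function $u\in C^\infty(M)$ with $\|u\|=1$ and $\|(-\Delta+z^2+z(a'+\Gamma))u\|\le\lambda^{1-\nu}$.*

*Proof.* **Step 1: reduction to one dimension.** Lift $\gamma_n$ to a geodesic $\tilde\gamma$ of the universal cover. Use polar coordinates $(s,x)$ centered at $\tilde\gamma(-2\tau-1)$. Here $x\in\mathbb R^{d-1}$ is an angular chart with $x=0$ on $\tilde\gamma$, and the radial variable $s$ is shifted to agree with the parameter of $\tilde\gamma$.

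The metric is $ds^2+g_s(x)$, with volume $J\,ds\,dx$. For $|s|\le2\tau$ and $|x|\le1$, negative curvature gives $g_s\ge c\,dx^2$. The Jacobi equation and Gronwall's lemma bound each derivative of $g_s$ by $Ce^{C\tau}$. Hence, for $v=J^{-1/2}\phi(x)W(s)$,
$$\|v\|=\|\phi\|_{L^2(dx)}\|W\|_{L^2(ds)},\qquad\Delta v=J^{-1/2}(\phi W''+W\mathcal L\phi).$$
Here $\mathcal L$ is a second order operator in $x$. Its coefficients, and those of $g_s$, are $O(e^{C_1\tau})$ for some $C_1$ depending only on $M$. We fix
$$\kappa=\frac1{8C_1},\qquad\nu=\frac14\min\Big(\frac18,\frac{\kappa b_*}8\Big).$$
Then $e^{C_1\tau}=\lambda^{1/8}$ and $\tau^{-1}\log(1/\mu)\le\nu/\kappa\le b_*/8$.

Let $\phi$ be an $L^2$-normalized bump of radius $\lambda^{-1/4}$ centered at $0$, and let $W$ be supported in $[-2\tau,2\tau]$. Then $\|\mathcal L\phi\|\le C\lambda^{5/8}$. Every point $(s,x)$ of $\operatorname{supp}v$ lies within $C\lambda^{-1/8}$ of $\tilde\gamma(s)$.

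Fix an even $\psi\in C_c^\infty((-\rho,\rho);[0,1])$ equal to $1$ near $0$. On the balls $B(\tilde\gamma(\pm\tau),\rho)$, set
$$\Gamma=-4\mu\,\psi\big(\operatorname{dist}(\cdot,\tilde\gamma(\pm\tau))\big)\cos(2\lambda s).$$
Project this function to $M$ and extend it by zero. It has the required support and bounds, since $|\nabla s|=1$.

By Lemma 4.1(1), a point of $\operatorname{supp}v$ that projects into $B(p_\pm,2\rho)$ lies within $5\rho$ of $\tilde\gamma(\pm\tau)$. The covering map is injective on that neighborhood. Therefore, on $\operatorname{supp}v$, the lift of $a'+\Gamma$ equals
$$m(s)-4k(s)\cos(2\lambda s)+O(\lambda^{-1/8}),\tag{4.1}$$
where
$$m=a'\circ\gamma_n,\qquad k(s)=\mu\big(\psi(s+\tau)+\psi(s-\tau)\big).$$

**Step 2: the coupled equations.** We look for real amplitudes $L$ and $R$ solving
$$L'=-(\sigma-m/2)L-kR,\qquad R'=(\sigma-m/2)R+kL,\tag{4.2}$$
with $R=0$ for $s\le-\tau-\rho$ and $L=0$ for $s\ge\tau+\rho$. Writing $(L,R)=A(\cos\alpha,\sin\alpha)$, the system becomes
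$$\alpha'=(2\sigma-m)\sin\alpha\cos\alpha+k,\qquad(\log A)'=(\sigma-m/2)(\sin^2\alpha-\cos^2\alpha).$$
We start from $\alpha(-\tau-\rho)=0$ and must reach $\alpha(\tau+\rho)=\pi/2$. Since $k\ge0$, the angle cannot cross $0$ or $\pi/2$ downwards. By Lemma 4.1(2), $\int_{|s|\le\tau+\rho}m\le C$, with $C$ independent of $a'$ and $n$.

For $\sigma=0$, we have $\alpha(\tau+\rho)\le\int k<\pi/2$ if $\mu_0$ is small.

Now take $\sigma=\tau^{-1}\log(1/\mu)$, and suppose that $\alpha(\tau+\rho)<\pi/2$. Then $y=\tan\alpha$ is finite and nonnegative on the whole interval, and
$$y'=(2\sigma-m)y+k(1+y^2).$$
The first mirror gives $y(-\tau+\rho)\ge c\mu$. Hence
$$y(\tau-\rho)\ge c\mu e^{4\sigma(\tau-\rho)}\ge c\mu^{-2}.$$
On the second mirror, $(1/y)'\le m/y-k$. Since $1/y$ remains positive, this forces $1/y(\tau-\rho)\ge c\mu$. The two bounds are incompatible if $\mu_0$ is small.

By continuity, some $\sigma\in(0,\tau^{-1}\log(1/\mu)]$ gives $\alpha(\tau+\rho)=\pi/2$. We fix it and normalize $A(0)=1$. The equation for $A$, Lemma 4.1(2)–(3) and $\sigma\le b_*/8$ give
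$$c\mu\le A(s)\le C\mu^{-1}\quad(|s|\le\tau+\rho),\qquad A(s)\le C\mu^{-1}e^{-b_*(|s|-\tau)/8}\quad(|s|\ge\tau+\rho).\tag{4.3}$$

**Step 3: the quasimode.** In this step, constants may depend on $a'$. Set
$$W_0=Le^{i\lambda s}+Re^{-i\lambda s}+\frac{ik}{4\lambda}\big(Le^{3i\lambda s}+Re^{-3i\lambda s}\big),$$
and apply the operator
$$-\partial_s^2-\lambda^2+i\lambda\big(m-2\sigma-4k\cos(2\lambda s)\big).$$
At order $\lambda$, the coefficients of $e^{i\lambda s}$ and $e^{-i\lambda s}$ are
$$i\lambda\big(-2L'+(m-2\sigma)L-2kR\big),\qquad i\lambda\big(2R'+(m-2\sigma)R-2kL\big).$$
Both vanish by (4.2). The third harmonics cancel because $-2i\lambda k+8\lambda^2\cdot\frac{ik}{4\lambda}=0$. The remainder is $O(A(s))$.

Let $W$ be the product of $W_0$ with a cutoff that equals $1$ on $|s|\le2\tau-1$, is supported in $|s|\le2\tau$, and has uniformly bounded derivatives. By (4.3), the cutoff adds an error $O(\mu^{-1}\lambda^{1-\kappa b_*/8})$. Combining this with (4.1) and the bound on $\mathcal L\phi$, we get, on the universal cover,
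$$\|(-\Delta+z^2+z(a'+\Gamma))v\|\le C\tau\mu^{-1}\lambda^{1-4\nu}.$$

Let $u'$ be the sum of the translates of $v$ by deck transformations. The support of $v$ is covered by $O(\tau)$ sets on which the covering map is injective. So the same bound holds for $u'$ on $M$, with one more factor $C\tau$.

By Step 1, only one sheet of $\operatorname{supp}v$ lies above each point of $B(p_+,2\rho)$. On the interval $|s-\tau|\le\rho$,
$$|W|^2=A^2+2LR\cos(2\lambda s)+O(A^2/\lambda),$$
and the oscillating term is negligible after one integration by parts. Thus $\|u'\|\ge c\mu$ by (4.3).

The function $u=u'/\|u'\|$ has error at most $C\tau^2\mu^{-2}\lambda^{1-4\nu}$. Since $\mu\ge\lambda^{-\nu}$, this is at most $\lambda^{1-\nu}$ for large $n$. $\square$

### 4.3. Summation and conclusion

The admissible frequencies $\lambda=e^{\tau_n/\kappa}$ form a geometric sequence. Since $\omega$ is concave and not Hölder,
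$$\liminf\frac{\log(1/\omega(1/\lambda))}{\log\lambda}=0$$
along this sequence.

Fix a small $\epsilon'>0$, and set $a^{(0)}=b$ and $\lambda_0=1$. Given $a^{(j-1)}$, apply Proposition 4.2 with $a'=a^{(j-1)}$, an admissible frequency $\lambda_j\ge2\lambda_{j-1}$, and
$$\mu_j=\epsilon'2^{-j}\omega(1/\lambda_j).$$
We choose $\lambda_j$ large, and such that
$$\omega(1/\lambda_j)\le1/\lambda_{j-1},\qquad\mu_j\ge\lambda_j^{-\min(\nu,1/j)}.\tag{4.4}$$
This produces $\Gamma_j$, $z_j=-\sigma_j+i\lambda_j$ and $u_j$. Put $a^{(j)}=a^{(j-1)}+\Gamma_j$ and $a=b+\sum_j\Gamma_j$.

The $\Gamma_j$ are supported where $b$ is bounded below, and $\sum_j\|\Gamma_j\|_\infty\le4\epsilon'$. For small $\epsilon'$, the induction can therefore continue, and assertion (1) of Theorem 3 holds.

If $r=\operatorname{dist}(x,y)$, monotonicity and concavity of $\omega$ give
$$|\Gamma_j(x)-\Gamma_j(y)|\le C\mu_j\min(1,\lambda_jr)\le C\epsilon'2^{-j}\omega(r).$$
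This proves assertion (2).

By (4.4), $\|a-a^{(j)}\|_\infty\le C/\lambda_j$. Hence, for large $j$,
$$\|(-\Delta+z_j^2+z_ja)u_j\|\le2\lambda_j^{1-\nu}.$$
Elliptic regularity gives $\|(u_j,z_ju_j)\|_{H^2\times H^1}\le C\lambda_j^2$. Let $w_j$ solve (1.1) with these data. Comparing $w_j$ with $e^{z_jt}u_j$ by Duhamel's formula, we find
$$\big(2E(w_j)(t)\big)^{1/2}\ge\lambda_je^{-\sigma_jt}-2t\lambda_j^{1-\nu}.$$
Take
$$t_j=\frac{\nu\kappa\,(\log\lambda_j)^2}{2\log(1/\mu_j)}.$$
Then $e^{-\sigma_jt_j}\ge\lambda_j^{-\nu/2}$ and $t_j=O((\log\lambda_j)^2)$. So $E(w_j)(t_j)\ge1$ for large $j$, and
$$R_a(t_j)\ge c\lambda_j^{-2}.\tag{4.5}$$
By (4.4), $t_j\ge cj\log\lambda_j$. Thus (4.5) excludes exponential decay, which proves assertion (3).

If $\omega(r)=\exp(-|\log r|^\theta)$ near $0$, we can also take $\lambda_j$ so large that $\log(1/\mu_j)\le2(\log\lambda_j)^\theta$. Then $t_j\ge c(\log\lambda_j)^{2-\theta}$, and (4.5) gives $R_a(t_j)\ge\exp(-Ct_j^{1/(2-\theta)})$. This proves Theorem 3. $\square$

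*Proof of Corollary 1.1.* If $\omega$ is Hölder, apply Theorem 2 with $\theta=1$. Otherwise, apply Theorem 3 to any nonzero smooth $b\ge0$ that vanishes on a closed geodesic. The resulting damping has modulus $O(\omega)$, because concavity gives $\omega(r)\ge cr$ for bounded $r$. $\square$

*Proof of Corollary 1.2.* Condition (GCC) is open in the uniform norm and implies exponential decay. Conversely, suppose that $b$ vanishes along a complete geodesic. We may assume $b\not\equiv0$.

Regularizing $(b-\eta)_+$ for small $\eta>0$ gives a nonzero smooth $b'\ge0$ that is uniformly close to $b$ and vanishes on $\{b<\eta/2\}$. The closure of the undamped orbit contains a recurrent point. By the Anosov closing lemma, $\{b<\eta/2\}$ then contains a closed geodesic. Theorem 3 applied to $b'$ concludes the proof. $\square$

We close with three remarks on the scope of these results.

- Theorem 2 does not cover characteristic functions of polygons with geodesic sides, which are the analogues of the dampings in [BG20, Rou23]. Geodesics running along a side prevent $\Omega_a$ from tending to zero. We do not know whether all such dampings give exponential decay.
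- Sections 2 and 3 use the dimension and the Anosov property only through Proposition 2.1. Theorem 2 therefore holds on any compact manifold where that estimate is available.
- We have not determined the slowest possible decay for dampings that are merely bounded, and bounded below on an open set.
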